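\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,bm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title{Chaotic solutions near plane Poiseuille flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the three-dimensional Navier--Stokes equations in a channel with no-slip walls, driven by a constant pressure gradient. We prove that for every sufficiently large Reynolds number outside a discrete set, there are periodic boxes in which the flow has a compact invariant set of positive topological entropy, arbitrarily close to plane Poiseuille flow. The set bifurcates from four oblique Tollmien--Schlichting waves on the upper branch of the neutral curve. We show that their interaction is dominated by streamwise streaks and compute it asymptotically. The amplitudes then obey a Lotka--Volterra system with two preys and two predators, for which we prove robust chaos. The proof is not computer-assisted.
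\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
We consider the incompressible Navier--Stokes equations for $(x,y,z)\in\R\times[-1,1]\times\R$,
\begin{equation}\label{NS}
\partial_t\bm u+\bm u\cdot\nabla\bm u-\nu\Delta\bm u+\nabla p=2\nu\hat{\bm x},\qquad \nabla\cdot\bm u=0,\qquad \bm u|_{y=\pm1}=0,
\end{equation}
with $\bm u$ and $p$ periodic in $x$ and $z$. Here $\hat{\bm x}=(1,0,0)$, and $\nu^{-1}$ is the Reynolds number. The plane Poiseuille flow $U\hat{\bm x}$, $U=1-y^2$, is a solution for every $\nu$.

Let $L_{k,\nu}$ be the linearized operator on perturbations proportional to $e^{i(\alpha x+\beta z)}$, where $k=(\alpha,\beta)$. For $\alpha>0$ put $\ka=|k|$ and $\eps=\nu/\alpha$. Write an eigenvalue as $\lambda=-i\alpha c$ and the wall-normal velocity as $-i\ka\phi(y)$. The spectrum consists of the Squire modes, which are always damped, and the eigenvalues of the Orr--Sommerfeld problem
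\begin{equation}\label{OS}
i\eps(\omega''-\ka^2\omega)+(U-c)\omega+2\phi=0,\qquad \omega=\phi''-\ka^2\phi,\qquad \phi(\pm1)=\phi'(\pm1)=0 .
\end{equation}
The case $\alpha<0$ follows by conjugation. We show that the interaction of neutral modes of \eqref{OS} produces chaotic solutions of \eqref{NS}.

\subsection{Background}
The asymptotic theory of Heisenberg and Lin \cite{Lin} predicts unstable eigenvalues of \eqref{OS}, the Tollmien--Schlichting waves, between a lower branch $\eps\sim\ka^6$ and an upper branch $\eps\sim\ka^{10}$. Grenier--Guo--Nguyen \cite{GGN} proved this instability. Almog--Helffer \cite{AH} proved stability of the even modes outside a slightly larger band, and Walters--Bassom \cite{WB} enclosed the critical Reynolds number by a computer-assisted proof. Li--Wang--Zhang \cite{LWZ} constructed both branches and verified simplicity and transversal crossing. By the Hopf theory of Joseph--Sattinger \cite{JS} and Iooss \cite{Io}, they obtained traveling waves. The direction of this bifurcation is computed numerically in \cite{BDG}.

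A traveling wave is steady in a moving frame. In the picture of Ruelle--Takens \cite{RT}, which is one of the motivations of \cite{LWZ}, it is the first step from laminar to chaotic motion. For channel flow the later steps have been observed in simulations \cite{Jim,CJ}. On the rigorous side, Cadiot \cite{Cad} recently gave a computer-assisted proof of chaos for the Kolmogorov flow on the two-dimensional torus, with force $\sin4y$ and viscosity $0.038$, and lifted it to tori of higher dimension. We know of no earlier proof of chaos for \eqref{NS}, or for another classical shear flow between rigid walls.

\subsection{Main results}
Let $\mathbb T_L=\R/L\mathbb Z$.

\begin{theorem}\label{main}
There exist $\nu_*>0$ and a set $\mathcal E\subset(0,\nu_*)$, with no accumulation point in $(0,\nu_*)$, such that the following holds. For every $\nu\in(0,\nu_*)\setminus\mathcal E$ and every $\rho>0$, there are $L>0$ and a compact set $\mathcal K\subset H^2(\mathbb T_L\times(-1,1)\times\mathbb T_L)$ such that
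\begin{enumerate}
\item $\mathcal K$ is a union of orbits of smooth solutions of \eqref{NS}, defined for all $t\in\R$;
\item $\|\bm u-U\hat{\bm x}\|_{L^\infty}\le\rho$ for all $\bm u\in\mathcal K$;
\item the Navier--Stokes flow on $\mathcal K$ has positive topological entropy.
\end{enumerate}
\end{theorem}

Thus the number of solutions in $\mathcal K$ that can be distinguished on $[0,T]$ at a fixed resolution grows exponentially with $T$. The orbits that we count differ in the moduli of their wave amplitudes, not merely by translations. Nothing is added to the constant force.

\begin{remark}
The box is large and depends on $\nu$ and $\rho$. The set $\mathcal K$ is not claimed to be an attractor, and $\nu_*$ is not explicit. We do not know whether $\mathcal E$ is empty. It enters only in Section~\ref{s:lattice}, where accidental neutral modes are avoided.
\end{remark}

\subsection{Notations}
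We write $\|\cdot\|$ for the $L^2$ norm in the wall-normal variable, and $D$ or a prime for the derivative in that variable. The relations $f\lesssim g$ and $f\sim g$ involve constants independent of $\ka$ and $\nu$. A subscript $h$ denotes the $(x,z)$ components of a vector.

\section{Main ideas and sketch of proof}
\subsection{Four interacting waves}
For fixed $\nu$, the upper branch is a curve in the $k$-plane. We choose a period lattice with four points $k_1,\dots,k_4$ on this curve. A linear deformation of the lattice has four parameters, so the four growth rates can be prescribed. On the center manifold the amplitudes satisfy, to leading order, the Lotka--Volterra system
\begin{equation}\label{amp}
\frac{d}{dt}|z_j|^2=2|z_j|^2\Big(\Re\lambda_j+\sum_l\Re C_{jl}\,|z_l|^2\Big).
\end{equation}

\subsection{The wave--streak interaction}
Two waves whose wave vectors are nearly mirror images force a streamwise vortex, and the vortex lifts up a streak. Each step gains a factor $\nu^{-1}$. This mechanism goes back to Benney--Lin \cite{BL}, and Hall--Smith \cite{HS} studied it formally for nearly planar waves in a channel.

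We put two waves near $(\alpha,\beta)$ and two near $(\alpha,-\beta)$, with $\beta=\ka^{17/5}$. This angle is small enough for the streak to act as a change of the two-dimensional profile, and large enough for the streak to dominate every other interaction. Between the two groups we obtain $\Re C_{jl}\approx g(1+s_j-s_l)$, where the $s_j$ are free parameters. The term $s_j-s_l$ comes from the change of phase speed. The constant comes from the much smaller change of growth rate, which is why we need a precise dispersion relation. Without this constant, \eqref{amp} would be Hamiltonian, and its chaotic orbits need not survive perturbation.

\subsection{Two preys and two predators}
Chaos in Lotka--Volterra systems has long been seen numerically \cite{ACT}. To prove it for our matrix, we pass to large amplitudes, where the dynamics is piecewise linear. Limits of this kind are studied in \cite{ADP}. The return map has many strongly expanding branches and one neutral direction. We control the neutral direction by choosing the branch according to a feedback rule, in the spirit of the blenders of Bonatti--D\'iaz \cite{BD}.

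\subsection{The other neutral modes}
The lattice is fine, and could meet parts of the neutral set about which we know nothing. We avoid them by an argument based on analyticity and van der Waerden's theorem. Only the harmonics of the $k_j$ escape this argument, and we exclude them directly.

\subsection{Organization of the paper}
Sections \ref{s:airy}--\ref{s:other} contain the linear theory. It reproves the part of \cite{LWZ} that concerns the upper branch, because we also need the dependence on the profile, the adjoint mode, and the absence of all other neutral modes. Section \ref{s:coef} computes the $C_{jl}$. Section \ref{s:LV} treats the Lotka--Volterra system, and Section \ref{s:lattice} chooses the lattice. Theorem \ref{main} is proved in Section \ref{s:proof}.

\section{The Airy equation}\label{s:airy}
In Sections \ref{s:airy}--\ref{s:coef} we use the symmetry in $y$ and work with $Y=1+y\in[0,1]$, so that $U=2Y-Y^2$. Fix a real function $u$ with
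\begin{equation}\label{u}
\|u\|_{H^4}\le1,\qquad u(0)=u'(1)=u'''(1)=0 .
\end{equation}
For small real $t$, small $\eps$, $\ka\le1$, $\Im c\ge0$ and $|c|\le\frac12$, set
\begin{gather*}
U_t=U+tu,\qquad \tau=U_t'(0),\qquad W=U_t-c,\qquad \delta=\eps^{1/3},\qquad d=|W|+\delta,\\
\A=i\eps(D^2-\ka^2)+W,\qquad \tn{\omega}=\|d\omega\|+\delta^2\|\omega'\|+\eps\|\omega''\| .
\end{gather*}
Define $Y_c$ by $U_t(Y_c)=\max(\Re c,0)$. The norm $\tn\omega$ controls $\delta^{1/2}\|\omega\|_{L^1}$, $\delta\|\omega\|$ and $\delta^{5/2}\|\omega'\|_\infty$. We invert $\A$ with $\omega(0)=0$, and with $\omega'(1)=0$ or $\omega(1)=0$ according to parity.

\begin{lemma}\label{l:A}
It holds that $\tn{\A^{-1}f}\lesssim\|f\|$.
\end{lemma}
\begin{proof}
Let $\A\omega=f$. The imaginary part of $\langle f,\omega\rangle$ and the real part of $\langle f,(\Re W)\omega\rangle$ give
\[
\eps\|\omega'\|^2+\Im c\,\|\omega\|^2\le\|f\|\|\omega\|,\qquad \|(\Re W)\omega\|^2\lesssim\|f\|^2+\eps\|\omega'\|\|\omega\| .
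\]
The set $|\Re W|\le\delta$ has measure $O(\delta)$, and $\|\omega\|_\infty^2\le2\|\omega\|\|\omega'\|$. Hence
\[
\|\omega\|^2\lesssim\delta\|\omega\|\|\omega'\|+\delta^{-2}\|f\|^2\lesssim(\|f\|/\delta)^{1/2}\|\omega\|^{3/2}+\delta^{-2}\|f\|^2 .
\]
So $\delta\|\omega\|\lesssim\|f\|$, and the other bounds follow. Existence follows from the Fredholm alternative.
\end{proof}

\subsection{The wall layer}
We use the Airy corrector of \cite{CLWZ,AH}. Let $Z$ be the function $\mathrm{Ai}\big(e^{i\pi/6}(\tau Y-c)/(\eps\tau^2)^{1/3}\big)$, normalized by $Z(0)=1$ and cut off smoothly near $Y=1$. Put $\delta_w=(\eps/(|c|+\delta))^{1/2}$. Then, for $j\le2$,
\begin{equation}\label{Z1}
|Z^{(j)}|\lesssim\delta_w^{-j}e^{-Y/(C\delta_w)},\qquad \|\A Z\|\lesssim\delta_w^{5/2},\qquad \Big|\int_0^1Z\Big|\gtrsim\delta_w .
\end{equation}
If $|c|/\delta$ is large and $m^2=c/(i\eps)$ with $\Re m>0$, then
\begin{equation}\label{Z2}
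-Z'(0)/m,\qquad m\int_0^1Z,\qquad m^2\int_0^1YZ\qquad\text{are all }1+O(\delta_w/|c|).
\end{equation}
These facts follow from the standard asymptotics of $\mathrm{Ai}$. For $|c|\lesssim\delta$, the last bound in \eqref{Z1} also uses the classical result that $A_0(s)=\int_{e^{i\pi/6}s}^\infty\mathrm{Ai}$ has no zero with $\Im s\le0$ \cite{Was,Rom,CLWZ}.

\subsection{The critical layer}
As in \cite{LWZ}, the critical layer is described by a Scorer function. Let
\[
\Theta(s)=i\int_0^\infty e^{-isr-r^3/3}\,dr,\qquad \zeta=\sigma^{-1}\Theta(W/\sigma),\qquad \sigma^3=\eps W'(Y_c)^2 .
\]
Then $i\Theta''+s\Theta=1$ and $\int_\R\Im\Theta=\pi$. For $\Im s\le0$ we have $|\Theta^{(j)}(s)|\lesssim(1+|s|)^{-1-j}$ and $\Theta=1/s+O(s^{-4})$. It follows that
\begin{equation}\label{zeta}
|\zeta^{(j)}|\lesssim d^{-1-j}\quad(j\le2),\qquad |\A\zeta-1|\lesssim\delta^3d^{-2},\qquad \Big|\int_Y^1\zeta\Big|\lesssim1+|\log d(Y)| .
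\end{equation}

\begin{lemma}\label{l:crit}
Let $F\in H^1$, with $F(1)=0$ in the Dirichlet case. Let $F_\delta$ be its mollification at scale $\delta$, after even reflection at $0$ and reflection at $1$ according to parity. Then
\[
\A^{-1}F=F_\delta\zeta-F_\delta(0)\zeta(0)Z+r,\qquad \tn r\lesssim\delta\|F\|_{H^1}.
\]
\end{lemma}
\begin{proof}
The function $r$ satisfies the boundary conditions, and
\[
-\A r=F_\delta-F+F_\delta(\A\zeta-1)+i\eps(2F_\delta'\zeta'+F_\delta''\zeta)-F_\delta(0)\zeta(0)\A Z .
\]
By \eqref{Z1} and \eqref{zeta}, this is $O(\delta\|F\|_{H^1})$ in $L^2$. Now apply Lemma \ref{l:A}.
\end{proof}

The upper branch lies in the regime
\begin{equation}\label{reg}
C_0^{-1}\le\eps/\ka^{10}\le C_0,\qquad c\in\R,\qquad C_0^{-1}\le c/\ka^2\le C_0,\qquad |t|\le\ka^{4/3},
\end{equation}
where $C_0$ is any large constant and $\ka$ is small depending on $C_0$. Here $Y_c\sim\ka^2$, $\delta\sim\ka^{10/3}$ and $\delta_w\sim\ka^4$. For $\omega=\A^{-1}F$ and $\|F\|_{H^1}\le1$, Lemma \ref{l:crit} gives
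\begin{gather}
\|\omega\|_{L^1}\lesssim|\log\ka|,\qquad \|\omega^{(j)}\|\lesssim\delta^{-1/2-j}\quad(j\le2),\qquad \eps|\omega'(0)|\lesssim\ka^4,\label{c1}\\
\Im\int_0^1\omega=\frac{\pi\Re F(Y_c)}{W'(Y_c)}+O\big(\delta^{1/2}+|\log\ka|\,\|\Im F\|_\infty\big).\label{c2}
\end{gather}
For \eqref{c2}, note that $\Im\zeta=O(\delta^3d^{-4})$ has integral $\pi/W'(Y_c)+O(\delta)$.

\section{Slow modes, fast modes and the dispersion relation}\label{s:disp}
Throughout this section we assume \eqref{reg}. We write $\mathrm{Orr}\,\phi=\A\omega-W''\phi$, where $\omega=\phi''-\ka^2\phi$.

\subsection{The inhomogeneous problem}
\begin{lemma}\label{l:solve}
The equation $\mathrm{Orr}\,\phi=f$ is uniquely solvable under each of the following sets of conditions.

\emph{(a)} $\omega(0)=\phi(1)=\phi'(1)=\omega'(1)=0$. Then $\|\phi\|_\infty+\tn\omega\lesssim\|f\|$.

\emph{(b)} $\phi(0)=\phi'(0)=\phi(1)=\omega(1)=0$. Then $\|\phi\|_\infty+\ka^{11/3}\|\omega\|\lesssim\|f\|$.
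\end{lemma}
\begin{proof}
It suffices to prove the bounds. Write $\omega=\omega_s+\omega(0)Z$. In case (b) we have $\int_0^1\omega\sinh\ka(1-Y)=0$, so $\delta_w|\omega(0)|\lesssim\|\omega_s\|_{L^1}$. In both cases Lemma \ref{l:A} and \eqref{Z1} give
\[
\tn{\omega_s}+\delta^{1/2}\delta_w|\omega(0)|\lesssim\|f\|+\|\phi\| .
\]
It remains to bound $\|\phi\|_\infty$. Suppose that $\ka\to0$, $\|f\|\to0$ and $\|\phi\|_\infty=1$. Then $\phi$ is bounded in $H^2$ away from $Y=0$, and $\|\phi'\|_\infty\lesssim\delta^{-1/2}$. Hardy's inequality bounds $\phi'$ in $L^2(Y_c,1)$, and the oscillation of $\phi$ on $[0,Y_c]$ is $O(\ka^{1/3})$. So a subsequence converges uniformly to a nonzero solution of $U\phi''+2\phi=0$. The limit has $\phi(1)=\phi'(1)=0$ in case (a), and $\phi(0)=\phi(1)=0$ in case (b). The first is impossible. So is the second, because the solutions vanishing at $0$ are the multiples of $U$.
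\end{proof}

Around a real point $(\ka,\eps,c,0)$, consider the complex polydisc in $(\ka,\eps,c,t)$ with radii $\eta\ka$, $\eta\eps$, $\eta\delta$, $\eta\ka^{4/3}$, where $\eta$ is a small constant. On it $|tu|\lesssim\eta d$, so the operators change by $O(\eta)$ in the norms above. Hence Lemmas \ref{l:A} and \ref{l:solve}(a) remain valid there, with holomorphic dependence on the parameters. So do \eqref{Z1} and \eqref{Z2}.

\subsection{The two even solutions}
Let $S$ be the solution operator of Lemma \ref{l:solve}(a). Let $\phi_a''=Z$, with $\phi_a=0$ near $Y=1$. The even solutions of $\mathrm{Orr}\,\phi=0$ are spanned by the slow and fast modes
\[
\phi^s=W+\phi_1,\quad \phi_1=S\big(\ka^2W^2-i\eps(D^2-\ka^2)^2W\big),\qquad \phi^f=\phi_a-S(\mathrm{Orr}\,\phi_a).
\]
Since $\|\mathrm{Orr}\,\phi_a\|\lesssim\delta_w^{5/2}\sim\ka^{10}$, we get from \eqref{Z2}
\begin{equation}\label{fast}
\phi^f(0)=m^{-2}(1+O(\ka^2)),\qquad (\phi^f)'(0)=-m^{-1}(1+O(\ka^2)).
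\end{equation}
The even eigenvalues are therefore the zeros of
\[
\F(\ka,\eps,c,t)=\tau\Big(\frac{\phi^s(0)}{(\phi^s)'(0)}-\frac{\phi^f(0)}{(\phi^f)'(0)}\Big).
\]
This function is holomorphic and bounded on the polydiscs, since $(\phi^s)'(0)=\tau+O(\ka^{1/3})$ there.

\begin{lemma}\label{l:F}
Let $I=\int_0^1U_t^2$. For real parameters,
\begin{align*}
\Re\F&=\ka^2I/\tau-c+O(\ka^4|\log\ka|),\\
\Im\F&=\pi\ka^4I^2U_t''(0)/\tau^4+\tau(\eps/2c)^{1/2}+O(\ka^{17/3}|\log\ka|).
\end{align*}
\end{lemma}
\begin{proof}
Let $\omega_1=\phi_1''-\ka^2\phi_1$. Up to a term that is $O(\eps)$ in $\tn\cdot$, and negligible below, $\omega_1=\A^{-1}F$ with $F=W''\phi_1+\ka^2W^2$. Lemma \ref{l:solve} and Hardy's inequality give $\|\phi_1\|_\infty+\|\phi_1'\|_{L^2(Y_c,1)}\lesssim\ka^2$. By \eqref{c1}, $\|\phi_1'\|_\infty\lesssim|\log\ka|(\ka^2+\|\phi_1'\|)$. As $Y_c\lesssim\ka^2$, these bounds combine to give
\begin{equation}\label{phi1}
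\|\phi_1\|_{H^1}+\|F\|_{H^1}\lesssim\ka^2,\qquad \|\phi_1'\|_\infty\lesssim\ka^2|\log\ka|,\qquad \eps\|\omega_1''\|\lesssim\ka^{11/3}.
\end{equation}
Hence $\xi=\Im\phi_1$ satisfies $W\xi''-(W''+\ka^2W)\xi=O(\ka^{11/3})$ in $L^2$, with zero Cauchy data at $1$. We have $s-Y\lesssim W(s)$ for $Y_c\le Y\le s$. Gronwall's inequality then gives $|\xi|\lesssim\ka^{11/3}$ on $[Y_c,1]$, and \eqref{phi1} extends this bound to $[0,1]$.

Integrating the equation from the center shows that every even solution satisfies
\begin{equation}\label{int}
W'\phi-W\phi'=\ka^2\int_Y^1W\phi+i\eps\omega'+i\eps\ka^2\int_Y^1\omega .
\end{equation}
For $\phi^s$ at $Y_c$, this gives $\phi_1(Y_c)=\ka^2I/\tau+O(\ka^{11/3})$. Since $\phi_1'(0)=-\int_0^1(\omega_1+\ka^2\phi_1)$, we obtain from \eqref{c2}
\[
\Im(\phi^s)'(0)=-\pi\ka^2IU_t''(0)/\tau^2+O(\ka^{11/3}|\log\ka|).
\]
At $Y=0$, \eqref{int} and \eqref{c1} give $\tau\phi^s(0)+c(\phi^s)'(0)=P+O(\ka^6)$, where $P=\ka^2\int_0^1W\phi^s$. Here $P=\ka^2I+O(\ka^4)$ and $\Im P=O(\ka^{17/3})$. With \eqref{fast}, we get
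\[
\F=P/(\phi^s)'(0)-c+\tau/m+O(\ka^6),\qquad 1/m=e^{i\pi/4}(\eps/c)^{1/2}.
\]
The lemma follows.
\end{proof}

\subsection{The upper branch and its dependence on the profile}
\begin{proposition}\label{p:branch}
There are analytic functions $c_*,\eps_*$ on an interval $(0,\ka_0)$ such that $\F(\ka,\eps_*,c_*,0)=0$ and, as $\ka\to0$,
\[
c_*=(\tfrac4{15}+o(1))\ka^2,\qquad \eps_*=(\tfrac{\pi^2}8+o(1))c_*^5,\qquad \frac{dc_*}{d\ka}=O(\ka),\qquad \frac{\ka}{\eps_*}\frac{d\eps_*}{d\ka}\to10 .
\]
The eigenvalue through $c_*$ satisfies $\partial_\eps\Im c>0$. Its derivative $\dot c(u)=\partial_tc$ satisfies, uniformly under \eqref{u},
\begin{equation}\label{cdot}
\Re\dot c(u)=c_*\big(R(u)+o(1)\big),\qquad \Im\dot c(u)=\tfrac\pi2c_*^2\big(\Gamma(u)+o(1)\big),
\end{equation}
where
\[
R(u)=\frac{15}4\int_0^1Uu-\frac{u'(0)}2,\qquad \Gamma(u)=\frac{11}4u'(0)-\frac{75}8\int_0^1Uu+\frac{u''(0)}2 .
\]
\end{proposition}
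\begin{proof}
The two remainders in Lemma \ref{l:F} extend holomorphically and boundedly to the polydiscs. Apply the two-constants theorem in each variable. On polydiscs smaller by a fixed factor, the remainders are then $O(\ka^{4-1/10})$ and $O(\ka^{17/3-1/10})$. By Cauchy's estimate we may differentiate the formulas of Lemma \ref{l:F}. The errors in $c\partial_c$, $\partial_t$, $\eps\partial_\eps$ and $\ka\partial_\ka$ are $o(\ka^2)$ in the first formula and $o(\ka^4)$ in the second. In particular,
\begin{equation}\label{Fc}
\partial_c\F=-1+o(1)\qquad\text{for }|\Im c|=o(\delta).
\end{equation}

At $t=0$ we have $\tau=2$, $I=\frac8{15}$ and $U''=-2$. Consider $(\ka^{-2}\Re\F,\ka^{-4}\Im\F)$ as a function of $(c/\ka^2,\eps/\ka^{10},\log\ka)$. It converges in $C^1$ to a map that is independent of $\ka$ and has a single nondegenerate zero. This gives $c_*$ and $\eps_*$.

At the zero, the two terms of $\Im\F$ are asymptotic to $-X$ and $X$, where $X=\pi c_*^2/2$. Let dots denote $t$-derivatives. From $\dot c=-\partial_t\F/\partial_c\F$ we get, to leading order, $\Re\dot c=c_*(\dot I/I-\dot\tau/\tau)$ and
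\[
\Im\dot c=-X\Big(2\frac{\dot I}I-4\frac{\dot\tau}\tau+\frac{u''(0)}{U''}\Big)+X\Big(\frac{\dot\tau}\tau-\frac{\Re\dot c}{2c_*}\Big).
\]
This is \eqref{cdot}. In the same way, $\eps\partial_\eps\Im c=(\frac12+o(1))X$.
\end{proof}

\subsection{The eigenfunction and its adjoint}
Let $(\eps,c,t)=(\eps_*,c_*,0)$. We normalize the eigenfunction as $\phi=\phi^s-(\phi^s)'(0)\phi^f/(\phi^f)'(0)$. By \eqref{Z1}, \eqref{c1} and \eqref{phi1},
\begin{equation}\label{phi}
\|\phi-U\|_{H^1}\lesssim\ka^2,\qquad \|\phi'\|_\infty+\|Y\phi''\|\lesssim1,\qquad \|\phi''\|\lesssim\ka^{-2},\qquad \|Y\phi'''\|\lesssim\ka^{-3}.
\end{equation}
The transposed problem is $(D^2-\ka^2)\A\psi+2\psi=0$, with $\psi$ even and $\psi(0)=\psi'(0)=0$.

\begin{lemma}\label{l:adj}
The transposed eigenfunction can be normalized so that
\begin{equation}\label{psi}
\|\psi-1\|\lesssim\ka^{1/3},\qquad \|\psi'\|\lesssim\ka^{-3},\qquad \|Y\psi'\|\lesssim\ka^{-1}.
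\end{equation}
Moreover, $N=\int_0^1(\psi'\phi'+\ka^2\psi\phi)\to2$. Hence $c_*$ is algebraically simple among the even modes, and
\begin{equation}\label{cdot2}
N\dot c(u)=\int_0^1\big[u(\psi'\phi'+\ka^2\psi\phi)-u'\psi'\phi\big].
\end{equation}
\end{lemma}
\begin{proof}
The function $\Xi=\A\psi$ is an even solution of $\mathrm{Orr}\,\Xi=0$. Its vorticity is $-2\psi$, which vanishes at the wall. So we may normalize it as $\Xi=\phi^s+O(1)\phi^f$. Then $\|\Xi-W\|_{H^1}\lesssim\ka^2$ and $\|\psi-1\|\lesssim\ka^2\delta^{-1/2}+\delta_w^{1/2}\lesssim\ka^{1/3}$.

Next, $\psi'$ vanishes at both ends, and $\A\psi'=(\Xi-W)'-W'(\psi-1)$. So $\|d\psi'\|\lesssim\ka^{1/3}$ by Lemma \ref{l:A}, which gives \eqref{psi}. It also gives $|\psi|\lesssim\ka^{-5/3}Y^{1/2}$ on $[0,Y_c/2]$. Now $\omega=-2+O(\delta_w^{-1})Z+O_{L^2}(\ka^{1/3})$, and therefore $N=-\int_0^1\psi\omega\to2$. Formula \eqref{cdot2} follows by differentiating the equation in $t$ and testing with $\psi$.
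\end{proof}

We extend $\dot c$ to complex $u$ by linearity.

\section{Absence of other neutral modes}\label{s:other}
\begin{proposition}\label{p:other}
Let $C_0^{-1}\le\eps/\ka^{10}\le C_0$, with $\ka$ small depending on $C_0$. If $\eps=\eps_*(\ka)$, then $c_*$ is the only eigenvalue of \eqref{OS} with $\Im c\ge0$, and it has no odd eigenfunction. If $\eps\le\eps_*(\ka)/2$, there is no eigenvalue with $\Im c\ge0$.
\end{proposition}
\begin{proof}
Take a sequence of eigenvalues $c=c_r+ic_i$ with $c_i\ge0$ and $\ka\to0$. We pass to subsequences freely.

\emph{Step 1: $c\to0$.} Suppose that $|c|$ stays away from $0$. Write $|\nabla\phi|^2=|\phi'|^2+\ka^2|\phi|^2$. Testing \eqref{OS} with $\bar\phi$ on $(-1,1)$ gives
\begin{equation}\label{energy}
\int(U-c_r)|\nabla\phi|^2=\|\phi\|^2,\qquad \eps\|\omega\|^2+c_i\|\nabla\phi\|^2\le2\|y\phi'\|\|\phi\| .
\end{equation}
So $\ell^2=1-c_r$ is positive and bounded, and $\|y\nabla\phi\|^2+\|\phi\|^2=\ell^2\|\nabla\phi\|^2$. Since $\|\nabla\phi\|^2\le\|\phi\|\|\omega\|$, we get $\tilde\eps=\eps/\ell^4\le1$ and $\gamma=c_i/\ell^2\le1$.

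In the variable $s=y/\ell$, equation \eqref{OS} keeps its form, with viscosity $\tilde\eps$ and $W=1-s^2-i\gamma$. Normalize $\|\nabla\phi\|=1$ in this variable. Then
\begin{equation}\label{energy2}
\int(1-s^2)|\nabla\phi|^2=\|\phi\|^2\le1,\qquad \tilde\eps\|\omega\|^2+\gamma\le2\|\phi\| .
\end{equation}
Let $1/\ell\to L\in(0,\infty]$, $\gamma\to\gamma_*$ and $\phi\rightharpoonup\phi_*\in H^1_0(-L,L)$. By assumption, $(L,\gamma_*)\ne(1,0)$. We claim that $\phi\to0$ in $H^1_{loc}(-L,L)$.

Suppose first that $\tilde\eps$ has a positive limit $\tilde\eps_*$. Then $L=\infty$, and $\omega$ is bounded in $L^2$, so the convergence is locally strong. Test the limit equation with $\chi^2\bar\omega_*$, where $\chi$ is a cutoff. The imaginary part gives
\[
\tilde\eps_*\|(\chi\omega_*)'\|^2\lesssim\|\chi'\omega_*\|^2+\int|\chi'\phi_*\phi_*'| .
\]
Letting $\chi\to1$, we find $\omega_*=0$ and $\phi_*=0$.

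Suppose next that $\tilde\eps\to0$. Testing with a cutoff times $\bar\omega$ gives $\tilde\eps\|\omega'\|^2\lesssim\tilde\eps^{-1/2}$ on compact subintervals. Hence $\A(\chi\omega)=-2\chi\phi+O_{L^2}(\tilde\eps^{1/4})$. Lemmas \ref{l:A} and \ref{l:crit} hold on any interval on which $\Re W$ has at most one zero, a simple one, with $\zeta=1/W$ if there is none. For $\chi$ supported in such an interval they give
\[
\chi\omega=-2(\chi\phi)_\delta\,\zeta+O_{L^1}(\tilde\eps^{1/12}).
\]
The primitives of $\zeta$ converge in $L^2$, and $\phi$ converges in $C^{1/4}_{loc}$. So the convergence is strong in $H^1_{loc}$, and
\[
\phi_*''=-\frac{2\phi_*}{1-s^2-i\gamma_*-i0}.
\]
Test this equation with $\bar\phi_*$. If $\gamma_*>0$, the imaginary part gives $\phi_*=0$. If $\gamma_*=0$ and $L<1$, then $1-s^2$ is a positive solution on $[-L,L]$, so again $\phi_*=0$. If $\gamma_*=0$ and $L>1$, the imaginary part gives $\phi_*(\pm1)=0$, and then $\phi_*\in H^2$. On $1<|s|<L$ we have $\phi_*''=2\phi_*/(s^2-1)$ with zero boundary values, so $\phi_*$ vanishes there. It then has zero Cauchy data at $\pm1$, and it vanishes in between by Gronwall's inequality. This proves the claim.

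If $L>1$, the claim and the first identity in \eqref{energy2} force $\|\nabla\phi\|\to0$. If $L\le1$, then $L<1$ or $\gamma_*>0$, and \eqref{energy2} gives $\|\phi\|\gtrsim1$. Both are contradictions.

\emph{Step 2: $\phi$ is even and $c=(\frac4{15}+o(1))\ka^2$.} We may take $\phi$ even or odd and return to $Y\in[0,1]$. Normalize $\|\phi\|_{H^1}=1$, let $\phi\rightharpoonup\phi_*$, and write $\omega=\omega_s+\omega(0)Z$. Lemmas \ref{l:A} and \ref{l:crit} give
\[
\omega_s=-2\phi_\delta\zeta+O_{L^1}\big(\delta^{1/2}+\delta\cdot\delta_w|\omega(0)|\big).
\]
We have $|\phi_\delta-\phi(Y_c)|\lesssim d^{1/2}$ and $|\phi(Y_c)|\lesssim|c|^{1/2}$. By \eqref{zeta}, $\int_Y^1\phi_\delta\zeta$ therefore converges to $\int_Y^1\phi_*/U$, both in $L^2$ and at $Y=0$. The condition $\phi'(0)=0$ reads
\[
\omega(0)\int_0^1Z=\phi'(1)-\int_0^1\omega_s-\ka^2\int_0^1\phi .
\]
Together with \eqref{Z1} and the $H^2$ bound near $Y=1$, it gives $\delta_w|\omega(0)|\lesssim1$. So the wall layer contributes $O(\delta_w^{1/2})$ to $\|\phi'\|$, and $\phi\to\phi_*$ in $H^1$. The limit solves $U\phi_*''+2\phi_*=0$ with $\phi_*(0)=0$. It is thus a nonzero multiple of $U$, and $\phi$ is even.

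Renormalize so that $\phi_*=U$. Then $\omega(0)\int_0^1Z\to2$. Lemma \ref{l:crit} gives $\eps|\omega_s'(0)|\lesssim\delta$, so \eqref{int} at $Y=0$ becomes
\[
\frac{i\eps Z'(0)}{\int_0^1Z}=-\Big(\frac4{15}+o(1)\Big)\ka^2 .
\]
The left side is $O(|c|+\delta)$ by \eqref{Z1}, so $|c|/\delta\to\infty$. By \eqref{Z2}, the left side is then $-c(1+o(1))$.

\emph{Step 3: conclusion.} Now $|\phi(Y_c)|\lesssim\ka$. Hence $\|\omega\|_{L^1}\lesssim1$ and $|\phi|\lesssim Y$. Test $\A\omega_s=-2\phi-\omega(0)\A Z$ with $\bar\omega_s$. Since $\int\phi\bar\omega$ is real,
\[
c_i\|\omega_s\|^2\lesssim|\omega(0)|\Big(\int_0^1|\phi Z|+\|\A Z\|\|\omega_s\|\Big)\lesssim\delta_w+\delta_w^{3/2}\|\omega_s\| .
\]
As $\int_0^1\omega_s\to-2$, we get $c_i\lesssim\ka^4=o(\delta)$. So $c$ is a zero of $\F$ in the region of \eqref{Fc}. There is at most one such zero, and it satisfies $(1+o(1))c_i=\Im\F(\ka,\eps,c_r,0)$. By Lemma \ref{l:F}, the right side is negative when $\eps\le\eps_*/2$.
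\end{proof}

We decrease $\ka_0$ so that the first assertion holds for all $\ka<\ka_0$.

\section{The interaction coefficients}\label{s:coef}
The upper branch is the connected analytic surface
\[
\mathcal C=\{(k,\nu):\ \alpha>0,\ |k|<\ka_0,\ \nu=\alpha\eps_*(|k|)\}.
\]
For small $\nu$, its section $\mathcal C_\nu$ is an analytic arc, symmetric under $\beta\mapsto-\beta$. For $k\in\mathcal C_\nu$, the only eigenvalue of $L_{k,\nu}$ on the imaginary axis is $-i\Omega=-i\alpha c_*$, and it is simple. The momentum equations give its eigenvector $\bm v$:
\begin{equation}\label{v}
v_y=-i\ka\phi,\qquad k\cdot v_h=\ka\phi',\qquad v_z=\beta\ka\,\A^{-1}J,\qquad J=\int_1^Y\A\phi .
\end{equation}
Here $-\alpha\ka J$ is the pressure, and $v_z(1)=0$. The dual vector $\bm v^\dagger$ has $v^\dagger_h=\psi'k/\ka$ and $v^\dagger_y=i\ka\psi$, so that $\int_0^1\bm v^\dagger\cdot\bm v=N$.

Let $k_1,\dots,k_4\in\mathcal C_\nu$, and regard each $\bm v_j$ as carrying its wave vector and frequency. Let $\bm w[\bm a,\bm b]$ be the response of the linearized equations to the force $-\nabla\cdot T$, where $T=\bm a\otimes\bm b+\bm b\otimes\bm a$. It has the sum of the wave vectors and the sum of the frequencies. Put
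\[
\mathcal B_j(\bm a,\bm w)=\int_0^1\bm v_j^\dagger\cdot(\bm a\cdot\nabla\bm w+\bm w\cdot\nabla\bm a)\,dY .
\]
Substitute $\sum z_j\bm v_j+\text{c.c.}$ into \eqref{NS} and expand to third order. For $l\ne j$, the coefficient of $z_j|z_l|^2$ in $dz_j/dt$ is
\begin{equation}\label{C}
C_{jl}=-\frac1{N_j}\Big(\mathcal B_j(\bm v_l,\bm w[\bm v_j,\bar{\bm v}_l])+\mathcal B_j(\bar{\bm v}_l,\bm w[\bm v_j,\bm v_l])+\mathcal B_j(\bm v_j,\bm w[\bm v_l,\bar{\bm v}_l])\Big).
\end{equation}
For $l=j$ it is half of this expression. We call the three fields $\bm w$ the difference, sum and mean modes.

For small $\nu$, choose $k_0\in\mathcal C_\nu$ with $\beta_0=\ka^{17/5}$, where $\ka=|k_0|$. This is possible by continuity. Then $\nu\sim\ka^{11}$, and we set $\theta=\beta_0/\ka=\ka^{12/5}$.

\begin{proposition}\label{p:coef}
Fix $M>0$. Let $k_1,\dots,k_4\in\mathcal C_\nu$ satisfy $\beta_1,\beta_2>0>\beta_3,\beta_4$ and $|\alpha_j-\alpha_0|\le M\nu\ka^2$. There are $g=g(\nu)\sim\ka^{-41/5}$ and an absolute constant $\gamma\ne0$ such that, as $\nu\to0$,
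\[
\Re C_{jl}=\begin{cases}o(g),&\beta_j\beta_l>0,\\[2pt] g\Big(1+\gamma\dfrac{\alpha_j-\alpha_l}{\nu\ka^2}+o(1)\Big),&\beta_j\beta_l<0.\end{cases}
\]
\end{proposition}

We show that every contribution except that of the streak is $O(\ka^{-8})=o(g)$.

\subsection{Preliminary bounds}
By Proposition \ref{p:branch},
\[
|\ka_j-\ka|\lesssim\ka^{13},\qquad \big||\beta_j|-\beta_0\big|\lesssim\ka^{53/5},\qquad |\Omega_j-\Omega_l|\lesssim\nu\ka^4 .
\]
The parameters $(\ka,\eps,c)$ of two waves thus differ by the relative amount $O(\ka^{12})$. On the polydiscs, $\|\phi\|_{H^1}\lesssim1$ and $\|\A^{-1}J\|\lesssim\delta^{-1}$. Cauchy's estimate gives
\begin{equation}\label{lip}
\|\phi_j-\phi_l\|_{H^1}\lesssim\ka^{10},\qquad \|(\A^{-1}J)_j-(\A^{-1}J)_l\|\lesssim\ka^{20/3}.
\end{equation}
We have $J\to J_0=\int_1^YU^2$ in $H^1$. So \eqref{c1} yields
\begin{equation}\label{vz}
\|v_z^{(n)}\|\lesssim\theta\ka^{1/3}\delta^{-n}\quad(n\le2),\qquad \|v_z\|_\infty\lesssim\theta\ka^{-4/3}.
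\end{equation}
Since $Wv_z=\beta\ka J-i\eps(D^2-\ka^2)v_z$ and $\|\phi-W\|_\infty\lesssim\ka^2$, we also have
\begin{equation}\label{phivz}
\phi v_z=\beta\ka(J_0+o(1)),\qquad \bar\phi v_z=\beta\ka(J_0+o(1))\qquad\text{in }L^2 .
\end{equation}
By \eqref{phi} and \eqref{vz},
\[
|v_y|\lesssim\ka Y,\qquad |v_y'|\lesssim\ka,\qquad |v_h|\lesssim1,\qquad \|v_h'\|\lesssim\ka^{-2},\qquad \|Yv_h'\|\lesssim\ka^{-3/5}.
\]
Let $\bm a$ be one of the waves or its conjugate. Let $\bm w$ vanish at the wall and have wave vector $O(\ka)$. Then \eqref{psi} and Hardy's inequality give
\begin{equation}\label{B}
\begin{aligned}
|\mathcal B_j(\bm a,\bm w)|&\lesssim\ka\|Y\psi'\|\|w_h'\|+\|\psi'\|\|a_h'\|\|w_y\|_\infty+\ka^2\|\bm w'\|\\
&\lesssim\|\bm w'\|+\ka^{-5}\|w_y\|_\infty .
\end{aligned}
\end{equation}

\subsection{The sum modes}
Let $\bm K=k_j+k_l$, $K=|\bm K|$ and $\bm G=\bm v_j\cdot\nabla\bm v_l+\bm v_l\cdot\nabla\bm v_j$. Write $w_y=-iK\phi_2$, so that the component of $w_h$ along $\bm K$ is $\phi_2'$. The function $\phi_2$ is odd in $y$. It solves an Orr--Sommerfeld equation in the regime \eqref{reg}, with source
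\[
f=O(\ka^{-1})\big(G_\parallel'-iKG_y\big),
\]
where $\parallel$ denotes the component along $\bm K$. For either wave, $v_\parallel=O(1)\phi'+O(\theta)v_z$ with constant coefficients. Hence
\[
\|f\|\lesssim\|Yv_\parallel''\|+\|v_h'\|+1\lesssim\ka^{-3}.
\]
Lemma \ref{l:solve}(b) gives $\|\phi_2\|_\infty\lesssim\ka^{-3}$ and $\|\phi_2''\|\lesssim\ka^{-20/3}$.

The component $\chi$ of $w_h$ orthogonal to $\bm K$ satisfies
\[
\|\A\chi\|\lesssim\theta\|\phi_2\|+\ka^{-1}\|G_h\|\lesssim\ka^{-3/5}.
\]
So $\|\chi'\|\lesssim\ka^{-109/15}$ by Lemma \ref{l:A}. By \eqref{B}, the sum modes contribute $O(\ka^{-8})$.

\subsection{The mean and difference modes}
Let $T=\bm v_j\otimes\bar{\bm v}_l+\bar{\bm v}_l\otimes\bm v_j$. The leading terms of $T_{xy}$ cancel, because $\phi_j$ and $\phi_l$ both equal the real function $U$ up to $O(\ka^2)$ in $H^1$. Together with \eqref{vz} and \eqref{phivz}, this gives
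\begin{equation}\label{T}
\begin{gathered}
\|T_{xy}\|\lesssim\ka^3,\qquad \|T_{zy}\|\lesssim\theta\ka^3,\qquad \|T_{yy}\|\lesssim\ka^2,\\
\|T_{xx}\|\lesssim1,\qquad \|T_{xz}\|\lesssim\theta\ka^{1/3},\qquad \|T_{zz}\|\lesssim\theta^2\ka^{-1}.
\end{gathered}
\end{equation}
A mean mode has $w_y=0$ and $\nu w_h''=T_{hy}'$. So $\|\bm w'\|\lesssim\ka^{-8}$.

Now let $\bm K=(K_1,K_2)=k_j-k_l\ne0$. Put $\Delta_K=D^2-K^2$ and $\mathcal M=K_1U-(\Omega_j-\Omega_l)$. Let $V=w_y$, and let $\chi$ be the component of $w_h$ along $\bm n=(K_2,-K_1)/K$. The component along $\bm K$ is $iV'/K$. Eliminating the pressure, we find
\begin{align}
\nu\Delta_K^2V-i(\mathcal M\Delta_KV+2K_1V)&=(\bm K\cdot T_{hh}\bm K-K^2T_{yy})'-i(D^2+K^2)\,\bm K\cdot T_{hy},\label{V}\\
\nu\Delta_K\chi-i\mathcal M\chi&=(K_2/K)U'V+\bm n\cdot(T_{hy}'+iT_{hh}\bm K).\label{chi}
\end{align}
Here $V$ is clamped and $\chi$ vanishes at the wall. Since $|K_1|+|\mathcal M|\lesssim\nu\ka^2$, the two left sides are small perturbations of $\nu\Delta_K^2$ and $\nu\Delta_K$. By \eqref{T} and $K\lesssim\ka^{17/5}$, we get $\|V\|_{H^2}\lesssim K\ka^{-8}$.

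Write $\chi=\chi_1+\chi_2$ according to the two terms on the right of \eqref{chi}. Then $\|\chi_2'\|\lesssim\ka^{-8}$. If $\beta_j\beta_l>0$, then $|K_1|\lesssim\ka^{13}$ and $|K_2|\lesssim\ka^{53/5}$, so the right side of \eqref{V} is $O(\ka^{16})$ in $H^{-2}$. Hence $\|V\|_{H^2}\lesssim\ka^5$ and $\|\chi_1'\|\lesssim\ka^{-6}$. With \eqref{B}, this proves the first case of Proposition \ref{p:coef}.

\subsection{The streak}
Let $\beta_j\beta_l<0$. Suppose for a moment that $\bm v_l$ is the exact mirror image of $\bm v_j$, so that $\bm K=(0,2\beta_j)$. Then $T_{yy}=2|v_y|^2$ and $T_{zz}=-2|v_z|^2$ are real, while $T_{zy}=2i\Im(\bar v_yv_z)$ is purely imaginary. So the right side of \eqref{V} is exactly real. By \eqref{phivz}, $T_{zy}=2i\beta_j\ka^2(J_0+o(1))$. The right side of \eqref{V} is therefore, in $H^{-2}$,
\[
\beta_0^2\ka^2\big(-8(U^2)'+4(U^2)'+o(1)\big)=-4\beta_0^2\ka^2\big((U^2)'+o(1)\big).
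\]
By \eqref{lip} and \eqref{T}, passing to the true $\bm v_l$ and $\bm K$ changes it by $O(\beta_0^2\ka^8)$.

Let $\Lambda=K_1/\nu=O(\ka^2)$. Let $u_s=(K_2/K)\chi_1$, the streamwise component of $\chi_1\bm n$. We expand \eqref{V} and \eqref{chi} in $\Lambda$, using $\mathcal M/\nu=\Lambda U+O(\ka^4)$. This gives $\|V\|_{H^2}\lesssim\ka^{-11/5}$ and, in $H^4$,
\begin{equation}\label{us}
u_s=-A\big(u^{(0)}+i\Lambda u^{(1)}+O(\ka^4)\big),\qquad A=\frac{4\beta_0^2\ka^2}{210\,\nu^2}\sim\ka^{-66/5}.
\end{equation}
The functions $u^{(0)}$ and $u^{(1)}$ are \emph{real}. They converge in $H^4$ to the solutions $u_0,u_1$ of
\[
V_0''''=210(U^2)',\qquad u_0''=U'V_0,\qquad V_1''''=UV_0''+2V_0,\qquad u_1''=Uu_0+U'V_1,
\]
with $V_n=V_n'=u_n=0$ at the walls.

The field $\bm w-u_s\hat{\bm x}$ contributes $O(\ka^{-8})$, by \eqref{B} and the bounds above. For the streak itself,
\begin{align*}
\mathcal B_j(\bm v_l,u_s\hat{\bm x})=\int_0^1\Big[&\,i\alpha_lu_s\Big(\psi_j'\,\frac{k_j\cdot v_{l,h}}{\ka_j}+\ka_j\ka_l\psi_j\phi_l\Big)\\
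&+\frac{i\alpha_j}{\ka_j}\psi_j'\big((\bm K\cdot v_{l,h})u_s-\ka_l\phi_lu_s'\big)\Big]dY .
\end{align*}
Here
\[
k_j\cdot v_{l,h}/\ka_j=\phi_l'+O(\theta)v_{l,z}+O(\ka^{12}),\qquad \bm K\cdot v_{l,h}=O(\theta\ka)v_{l,z}+O(\ka^{13}).
\]
Since $|u_s|\lesssim AY$, the terms with $v_{l,z}$ are bounded by
\[
\ka\theta A\|Y\psi'\|\|v_z\|\lesssim\theta^2\ka^{1/3}A=\ka^{77/15}A=o(\ka^5A).
\]
By \eqref{lip}, replacing $\phi_l$ by $\phi_j$ costs $O(\ka^8A)$. What remains is $i\alpha_jN_j\dot c(u_s)$, by \eqref{cdot2}. Now \eqref{cdot} and \eqref{us} give
\begin{equation}\label{ReC}
\Re C_{jl}=\alpha_j\Im\dot c(u_s)+o(\ka^5A)=-\alpha_0A\Big(\frac\pi2c_*^2\,\Gamma(u_0)+\Lambda c_*R(u_1)+o(\ka^4)\Big).
\end{equation}

It remains to check that the two constants do not vanish. In the variable $y$,
\begin{align*}
V_0&=y^7-7y^5+11y^3-5y,\\
u_0&=-\tfrac{59}{180}+\tfrac56y^4-\tfrac{11}{15}y^6+\tfrac14y^8-\tfrac1{45}y^{10},\\
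6930\,V_1&=-35y^{11}+385y^9-1518y^7+3234y^5-3279y^3+1213y .
\end{align*}
At the wall $y=-1$ we have $u_0'=-\frac{32}{45}$ and $u_0''=0$. Also $\int_{-1}^0Uu_0\,dy=-\frac{5120}{27027}$. Hence
\[
\Gamma(u_0)=-\frac{88}{45}+\frac{16000}{9009}=-\frac{2696}{15015}\ne0 .
\]
Two integrations by parts give $R(u)=\int_0^1\varpi u''\,dy$, where $\varpi=(-17+30y^2-5y^4)/16$. Thus
\[
R(u_1)=\int_0^1\varpi Uu_0\,dy+\int_0^1\varpi U'V_1\,dy=0.150\ldots+0.011\ldots\ne0 .
\]
So \eqref{ReC} proves Proposition \ref{p:coef}, with $g=-\frac\pi2\alpha_0Ac_*^2\,\Gamma(u_0)>0$ and $\gamma=15R(u_1)/(2\pi\Gamma(u_0))$. \qed

\section{The Lotka--Volterra system}\label{s:LV}
Divide the indices into the groups $\{1,2\}$ and $\{3,4\}$. For $s,\mu,\xi\in\R^4$, let
\begin{equation}\label{LV}
f_j(\xi)=\mu_j-\sum_l(1+s_j-s_l)e^{\xi_l},
\end{equation}
where $l$ runs over the group not containing $j$. In the next statement, the variable $\vartheta$ will carry the phases of the waves.

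\begin{proposition}\label{p:LV}
There exist $s,\mu\in\R^4$ with $s_1\ne s_2$ and $s_3\ne s_4$, a compact set $\mathcal G\subset\R^4$, and $T,\rho_1>0$ with the following property. Consider any vector field in $(\xi,\vartheta)\in\R^4\times\R^4$ that is sufficiently close to $(f(\xi),0)$ in $C^1$, uniformly near $\mathcal G\times\R^4$. For every $n$, it has $2^n$ orbits with $\xi(t)\in\mathcal G$ for all $t\ge0$, any two of which have $\xi$-components at distance at least $\rho_1$ at some time in $[0,nT]$.
\end{proposition}

\subsection{Choice of parameters}
For $j,l\in\{1,2\}$ put $H_{jl}=s_j-s_{2+l}-1$ and $G_{jl}=H_{jl}+2$. For any $a,p>0$ we can choose $s$ so that
\[
H=\begin{pmatrix}a+p&a\\a+2p&a+p\end{pmatrix}.
\]
The cross ratio $H_{11}H_{22}/(H_{12}H_{21})$ equals $(1-p^2/(a+p)^2)^{-1}$. That of $G$ is obtained by replacing $a$ with $a+2$. Given a large number $h$, we can therefore choose $a,p$ so that the cross ratios of $H$ and $G$ are $3h/2$ and $8h/9$. We then choose $\mu_1,\mu_2>0$ and $m_l=-\mu_{2+l}>0$ so that
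\begin{equation}\label{rh}
\frac{G_{2l}/\mu_2}{G_{1l}/\mu_1}=r_l,\qquad \frac{H_{j2}/m_2}{H_{j1}/m_1}=h_j,\qquad (r_1,r_2)=\Big(\frac34,\frac{2h}3\Big),\qquad (h_1,h_2)=\Big(\frac23,h\Big).
\end{equation}
In the variables $P_j=-\xi_j/\mu_j$ and $Q_l=-\xi_{2+l}/m_l$, the equation $\dot\xi=f(\xi)$ becomes
\begin{equation}\label{PQ}
\dot P_j=-1+\sum_l\frac{G_{jl}}{\mu_j}e^{-m_lQ_l},\qquad \dot Q_l=1-\sum_j\frac{H_{jl}}{m_l}e^{-\mu_jP_j}.
\end{equation}

\subsection{The large-amplitude limit}
On large scales, \eqref{PQ} alternates between two moves in the positive orthant.

\emph{Flight.} The point $(P,Q)$ moves with velocity $(-1,-1,1,1)$ until some $P_j$ vanishes.

\emph{Burst $(j,l)$.} First $Q$ moves in the direction $-(1,h_j)$ until some $Q_l$ vanishes. Then $P$ moves in the direction $(1,r_l)$ until $P_j$ equals the value that $Q_l$ had before the burst.

\begin{lemma}\label{l:trop}
Suppose that on a compact convex set of initial points these rules produce the same finite sequence of moves, and that each move ends at a uniquely determined index. Take transversal affine sections inside the first and the last flight, and dilate them by $E$. Then the transition map of \eqref{PQ} between them, rescaled by $E$, converges in $C^1$ as $E\to\infty$ to the affine map given by the rules.
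\end{lemma}
\begin{proof}
It suffices to treat one burst $(j,l)$, between sections in the adjacent flights. First drop the two exponentials that do not involve $P_j$ or $Q_l$. Then $(P_j,Q_l)$ solves a planar Hamiltonian system with
\[
\mathcal H=(P_j+a_1e^{-\mu_jP_j})+(Q_l+a_2e^{-m_lQ_l}),\qquad a_1,a_2>0 .
\]
By \eqref{rh}, the other two coordinates change by linear combinations of $t$ and the changes of $P_j$ and $Q_l$. The planar orbits are closed. After rescaling by $E$, they converge to triangles with sides on $P_j=0$, $Q_l=0$ and $P_j+Q_l=\text{const}$.

Let $\ell_1(e)$ and $\ell_2(e)$ be the lengths of the sublevel sets of the two summands of $\mathcal H$, at height $e$ above their minima. At infinity, $\ell_i'=1+O(1/e)$ and $\ell_i''=O(1/e^2)$. The period is the derivative of the enclosed area:
\[
\mathcal T(e)=\int_0^e\ell_1'(r)\,\ell_2'(e-r)\,dr,\qquad e=\mathcal H-\min\mathcal H .
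\]
Splitting the integral at $e/2$ shows that $\mathcal T/e\to1$ and $\mathcal T'\to1$.

The first limit shows that the two sides on the axes take time $o(E)$, so the rescaled orbit follows the rules. After one period, $(P_j,Q_l)$ returns to its starting point. So the outgoing flight line is the incoming one translated by $\mathcal T$ times a fixed vector, up to exponentially small terms. The rule translates it by $P_j+Q_l$ times the same vector. This gives the $C^1$ convergence for the truncated system.

Along these orbits, the dropped terms are $O(e^{-E/C})$ with their derivatives. A variation of the planar system can be written as $b_1J\nabla\mathcal H+b_2\nabla\mathcal H/|\nabla\mathcal H|^2$, where $J$ is the rotation by $\pi/2$. Here $b_2$ is constant and $|\dot b_1|\lesssim E|b_2|$. So the linearized flow is bounded by a power of $E$ for times $O(E)$. By Duhamel's formula, the dropped terms change the transition map by an exponentially small amount in $C^1$.
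\end{proof}

\subsection{The return map}
We use coordinates $(X,\sigma)=(X_1,X_2,\sigma)$ on $P_2=0$, as in the first row below. We work near $X_*=(\frac76,\frac43)$ and $\sigma=1$. Put
\[
S=X_1+\tfrac32X_2-\tfrac{13}6\sigma,\qquad \tilde S=X_2-\sigma+\tfrac23S,\qquad X_1^+=2\sigma-X_2+\tfrac12S .
\]
At $(X_*,1)$ these three quantities equal $1$, $1$ and $\frac76$. The rules give the following states just before each burst. We omit linear forms with coefficients $O(1)$ from the entries of size $h$, and with coefficients $O(1/h)$ from the others.
\[
\begin{array}{c|c|c|c}
\text{burst}&P&Q&\text{condition selecting }l\\\hline
(2,1)&(X_1-\sigma,\ 0)&(\sigma,\ hX_2)&\sigma<X_2\\
(2,2)&(X_1-\frac23\sigma,\ 0)&(\sigma,\ h(X_2-\sigma))&X_2-\sigma<\sigma\\
(1,2)&(0,\ h(X_2-\sigma))&(2\sigma-X_2+S,\ S)&\frac12S<2\sigma-X_2\\
(1,1)&(0,\ h\tilde S)&(X_1^+,\ S)&X_1^+<\frac32S
\end{array}
\]
The conditions hold strictly at $(X_*,1)$, and the indicated $P_j$ is the only coordinate of $P$ that vanishes.

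The burst $(1,1)$ now repeats. Each repetition lowers $P_2$ by $X_1^+/4$ and raises $Q_2$ by $X_1^+/3$. After $n$ such bursts,
\[
P=(X_1^+,\sigma_n^+),\qquad Q=\big(0,\tfrac n3X_1^++O(1)\big),\qquad \sigma_n^+=h\tilde S-\tfrac n4X_1^++O(1).
\]
Suppose that $\sigma_n^+$ is close to $1$. Then $\frac34X_1^+<\sigma_n^+<X_1^+$, so this sequence of bursts does occur. The next flight has length $\sigma_n^+$. It ends at the point with coordinates $(X^+,\sigma_n^+)$, where $X_2^+=\frac n{3h}X_1^++O(1/h)=\frac43\tilde S+O(1/h)$.

We have obtained affine branches $F_n:(X,\sigma)\mapsto(X^+,\sigma_n^+)$, with $n\sim h$. The derivatives of $X^+$ are bounded uniformly in $h$, and
\begin{equation}\label{ctrl}
X^+-X_*=\mathsf A(X-X_*)+\mathsf b(\sigma-1)+O(1/h),\qquad
\mathsf A=\begin{pmatrix}\frac12&-\frac14\\[2pt]\frac89&\frac83\end{pmatrix},\quad
\mathsf b=\frac{11}{108}\begin{pmatrix}9\\-32\end{pmatrix}.
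\end{equation}

\subsection{Proof of Proposition \ref{p:LV}}
The vectors $\mathsf b$ and $\mathsf{Ab}$ are linearly independent. So there is a row vector $\mathsf L$ such that $\mathsf A+\mathsf{bL}$ is nilpotent. Choose a norm on $\R^2$ in which this matrix has norm at most $\frac12$. Fix a small $\eta$, and then $\rho\ll\eta$ such that $|\mathsf L(X-X_*)|\le\eta/2$ whenever $|X-X_*|\le\rho$. The branch $F_n$ is defined on
\[
\mathcal D_n=\{|X-X_*|\le2\rho,\ |\sigma-1|\le2\eta,\ |\sigma_n^+-1|\le2\eta\}.
\]
These sets are disjoint, since $\sigma_n^+-\sigma_{n+1}^+$ is close to $\frac7{24}$. Only finitely many are nonempty. We extend $F_n$ by the identity in $\vartheta$.

Call a $C^1$ graph $\sigma\mapsto(X(\sigma),\vartheta(\sigma))$ over $[1-\eta,1+\eta]$ \emph{admissible} if its slope is at most $h^{-1/2}$ and $|X-X_*|\le\rho$ on it. Given such a graph, let $\sigma_0=1+\mathsf L(X(1)-X_*)$. Let $n_0$ be the integer part of $4h\tilde S/X_1^+$ at the point of the graph above $\sigma_0$.

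For $n=n_0$ and $n=n_0+1$, we have $\sigma_n^+=O(1)$ at that point. Moreover, $\partial_\sigma\tilde S=-\frac{22}9$ and $\partial_\sigma X_1^+=\frac{11}{12}$. So for large $h$, $d\sigma_n^+/d\sigma\le-2h$ along the graph. The graph therefore crosses $\mathcal D_n$ completely, on an interval within $O(1/h)$ of $\sigma_0$. The image of this piece is a graph over $[1-2\eta,1+2\eta]$ with slope $O(1/h)$. By \eqref{ctrl}, on the image,
\[
|X^+-X_*|\le|(\mathsf A+\mathsf{bL})(X(1)-X_*)|+O(h^{-1/2})\le\tfrac23\rho .
\]
Thus every admissible graph contains two arcs, in different sets $\mathcal D_n$, that are mapped onto admissible graphs.

Now fix $h$. The inequalities above have margins, so the conclusion persists under $C^1$-small changes of the finitely many branches. Use the section $P_2=E/2$ in the last flight, identified with $P_2=0$ by following the flight. By Lemma \ref{l:trop}, the conclusion holds for the return map of \eqref{PQ} for some large $E$, which we fix. It then holds for every vector field $C^1$-close to $(f,0)$. The orbits involved stay in a compact set $\mathcal G$, and the return times are bounded.

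By nested intervals, every infinite sequence of binary choices is realized by an orbit. The $\mathcal D_n$ are disjoint compact subsets of a transversal section. So two orbits whose $\xi$-components stay close enough return at nearly the same times and visit the same $\mathcal D_n$. Orbits that differ in one of their first $n$ choices are therefore separated as claimed. \qed

\section{Choice of the period lattice}\label{s:lattice}
Let $\mathcal N$ be the set of $(k,\nu)$, $k\ne0$, for which $L_{k,\nu}$ has two eigenvalues, possibly equal, with $\lambda_1+\bar\lambda_2=0$. It contains every parameter with an imaginary eigenvalue. At each of its points some eigenvalue has $\Re\lambda\ge0$.

The operators $L_{k,\nu}$ form an analytic family of sectorial operators with compact resolvent \cite{Kato}. So $\mathcal N$ is locally the zero set of the real-analytic function $\prod(\lambda_i+\bar\lambda_j)$, where the product runs over finitely many eigenvalues. We will use the following consequence repeatedly: a connected analytic family of parameters lies in $\mathcal N$ as soon as an open part of it does.

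By \eqref{energy}, all modes are damped if $\nu$ is large, if $|k|$ is large, or if $|\alpha|/\nu$ is small. Hence the section $\mathcal N_\nu$ is compact in $\R^2\setminus\{0\}$, locally uniformly in $\nu$. It has empty interior and contains no line segment.

The curve $\mathcal C_\nu$ is the zero set of $\mathfrak h=\log\nu-\log\alpha-\log\eps_*(|k|)$.

\begin{lemma}\label{l:indep}
Let $M$ be a real $2\times2$ matrix and $a\in\R^2$. If $\nabla\mathfrak h\cdot(Mk+a)$ is constant on a subarc of $\mathcal C_\nu$, then $M=0$ and $a=0$.
\end{lemma}
\begin{proof}
By analyticity it is constant on all of $\mathcal C_\nu$. Let $n(\ka)=\ka\eps_*'/\eps_*$. The parts even and odd in $\beta$ give
\begin{gather*}
m_{11}+nm_{22}+\frac{a_1}\alpha+n\,\frac{(m_{11}-m_{22})\alpha^2+a_1\alpha}{\ka^2}=\text{const},\\
\frac{m_{12}}\alpha+n\,\frac{(m_{12}+m_{21})\alpha+a_2}{\ka^2}=0 .
\end{gather*}
With $\alpha=\nu/\eps_*(\ka)$, these are analytic identities in $\ka$, so they hold on all of $(0,\ka_0)$. As $\ka\to0$, we have $\alpha\to\infty$ and $n\to10$. This forces $a=0$ and $M=m_{11}\mathrm{Id}$, with $m_{11}(1+n)$ constant.

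If $m_{11}\ne0$, then $\eps_*=C\ka^{10}$ exactly. The curve $\ka\mapsto((\ka,0),C\ka^{11})$ then lies in $\mathcal N$ for small $\ka$, hence for all $\ka$. This contradicts stability for large $\nu$.
\end{proof}

In particular, no nonzero affine vector field is tangent to a subarc of $\mathcal C_\nu$, and no subarc is straight.

\begin{proposition}\label{p:lattice}
Let $\mathcal O$ be an open subset of $\{(k_1,\dots,k_4,\nu):k_j\in\mathcal C_\nu\}$ that meets $\nu=\nu_0$, where $\nu_0$ is small. There is an open interval $\mathcal I\ni\nu_0$ with the following property. For all $\nu\in\mathcal I$ outside a locally finite set, there are a lattice $\mathbb L=Q^{-1}\mathbb Z^2$ with $Q\in\mathbb N$, points $r_1,\dots,r_4\in\mathbb L$, and $B\in GL_2(\R)$ such that
\begin{enumerate}
\item $(Br_1,\dots,Br_4,\nu)\in\mathcal O$;
\item $L_{Bq,\nu}$ has no imaginary eigenvalue for $q\in\mathbb L\setminus\{\pm r_j\}$;
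\item the map $B\mapsto(\mathfrak h(Br_j))_{j=1}^4$ is a local diffeomorphism at $B$;
\item there is no integer relation $\sum n_jr_j=0$ with $0<\sum|n_j|\le7$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{l:indep} and analyticity, the four functionals $M\mapsto\nabla\mathfrak h(k_j)\cdot Mk_j$ are independent for a dense set of quadruples on $\mathcal C_{\nu_0}$. Choose such a quadruple in $\mathcal O$, with $k_1,k_2$ independent. Put $r_1=(1,0)$, $r_2=(0,1)$, $B=(k_1\,|\,k_2)$ and $r=(r_3,r_4)=(B^{-1}k_3,B^{-1}k_4)$.

By the implicit function theorem, the conditions $Br_j\in\mathcal C_\nu$ determine an analytic function $B(r,\nu)$ on a box $\mathcal R\times\mathcal I$, on which (1) and (3) hold. For fixed $\nu$, the positions $t_j$ of the points $k_j$ along $\mathcal C_\nu$ are also local coordinates on $\mathcal R$. Let
\[
\mathcal Z=\{(r,q):\ (B(r,\nu)q,\nu)\in\mathcal N\text{ for all }\nu\in\mathcal I\}.
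\]
This set is locally defined by the vanishing of all $\nu$-derivatives of one analytic function at $\nu_0$. So it is a closed analytic set, and it is proper over $\mathcal R$.

If $(r,q)\notin\mathcal Z$, then $q$ can be neutral only for a locally finite set of $\nu$. Locally in $\nu$, only finitely many $q\in\mathbb L$ matter, and the mode $q=0$ is damped. So it suffices to find $Q$ and $r\in\mathcal R\cap Q^{-1}\mathbb Z^4$, satisfying (4), such that the fiber $\mathcal Z_r$ meets $\mathbb L$ only at the points $\pm r_j$.

\emph{Step 1: $\dim\mathcal Z\le4$.} Let $M(r)=(\partial_\nu B)B^{-1}$ at $\nu_0$. It is determined by $\nabla\mathfrak h(k_j)\cdot Mk_j=-1/\nu_0$ for $j=1,\dots,4$. The derivative $\partial_{t_j}M$ is annihilated by the three functionals with index different from $j$. It does not vanish on any open set, since otherwise $\nabla\mathfrak h\cdot Mk=-1/\nu_0$ on a subarc, contrary to Lemma \ref{l:indep}. So for generic $r$, the derivatives of $M$ span all $2\times2$ matrices.

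Suppose that $\dim\mathcal Z\ge5$. Since $\mathcal N_{\nu_0}$ has dimension at most one, there are an analytic arc $\gamma\subset\mathcal N_{\nu_0}$ and an open set of $r$ such that
\[
A(r,\nu)\gamma\subset\mathcal N_\nu\quad\text{for all }\nu\in\mathcal I,\qquad A(r,\nu)=B(r,\nu)B(r,\nu_0)^{-1}.
\]
As $\mathcal N_\nu$ has empty interior, the linear fields $A^{-1}\partial_rA$ are tangent to $\gamma$. Differentiating in $\nu$ at $\nu_0$, so are the fields $\partial_rM$. Then every linear field is tangent to $\gamma$, which is absurd.

By stratification of analytic sets \cite{BM}, over a smaller box $\mathcal R'$ the set $\mathcal Z$ is a finite union of graphs of analytic maps $q=F_i(r)$.

\emph{Step 2: the affine branches.} Suppose that $F_i(r)=A_3r_3+A_4r_4+a$. At $\nu_0$, the point
\[
BF_i(r)=\tilde A_3k_3+\tilde A_4k_4+Ba,\qquad \tilde A_n=BA_nB^{-1},
\]
stays in $\mathcal N_{\nu_0}$. So its derivatives in $t_1,\dots,t_4$ are all parallel. Neither $A_n$ has rank one, since $\mathcal N_{\nu_0}$ contains no segment. They are not both invertible, since $\mathcal C_{\nu_0}$ is not straight.

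If $A_3=A_4=0$, the same argument applied to $a_1k_1+a_2k_2$ gives $a_1a_2=0$. Suppose instead that $A_3$ is invertible and $A_4=0$; the remaining case is symmetric. Put $\Phi(k)=\tilde A_3k+Ba$. For $n=1,2$, the affine field $\tilde A_3^{-1}\partial_{t_n}\Phi$ is tangent to a subarc of $\mathcal C_{\nu_0}$, so it vanishes. Thus $Ba$ and $\tilde A_3$ do not depend on $t_1,t_2$. The first fact gives $a=0$. For the second, vary $t_2$ and then $t_1$ in $\tilde A_3B=BA_3$. This shows that every $k_1$ in a subarc is an eigenvector of $\tilde A_3$, so $\tilde A_3$ is scalar.

In all cases $F_i=\lambda r_j$ for some $j$ and some real $\lambda\ne0$. Then $(\lambda k,\nu)\in\mathcal N$ on an open subset of $\mathcal C$, hence on all of $\mathcal C$. The wave vector $|\lambda|k$ has parameters $(|\lambda|\ka,\eps_*(\ka)/|\lambda|)$. If $|\lambda|\ge2$, Proposition \ref{p:other} shows that it is damped for small $\ka$. So either $\lambda=\pm1$, or $\lambda$ is not an integer.

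\emph{Step 3: an arithmetic choice.} Let $b$ be a common denominator of the rational numbers $\lambda$ that occur in Step 2. Choose $e\in\mathbb Z^4$ and $r_*\in\mathcal R'$ such that $\partial_e^2F_i(r_*)\ne0$ for every non-affine $F_i$, and such that (4) holds near $r_*$. For large $Q\equiv1\pmod b$, take $r^{(0)}$ within $O(1/Q)$ of $r_*$, with $Qr^{(0)}\equiv(1,0,1,0)\pmod b$. Put $r^{(n)}=r^{(0)}+nbe/Q$ for $1\le n\le n_1$.

At these points each $Qr_j$ has a coordinate congruent to $1$ modulo $b$. So $\lambda r_j\notin\mathbb L$ for the non-integer $\lambda$ of Step 2. Suppose that for every $n$, some non-affine $F_i(r^{(n)})$ lies in $\mathbb L$. If $n_1$ is large, depending only on the number of branches, van der Waerden's theorem gives a three-term progression of indices $n$ with the same $i$. The corresponding second difference of $F_i$ lies in $\mathbb L$. It is nonzero and $O(Q^{-2})$, which is impossible for large $Q$. So one of the $r^{(n)}$ has the required property.
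\end{proof}

\section{Bifurcation of chaotic solutions}\label{s:proof}
\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: the waves.} Fix $s$ and $\mu$ from Proposition \ref{p:LV}. For small $\nu_0$, take $k_j\in\mathcal C_{\nu_0}$ as in Proposition \ref{p:coef}, with $\alpha_j=\alpha_0+\nu_0\ka^2s_j/\gamma$. As $\nu_0\to0$, the matrix $-g^{-1}\Re C_{jl}$ tends to the matrix of \eqref{LV}. So there is $\nu_*$ such that, for $\nu_0<\nu_*$, the field
\[
\tilde f_j(\xi)=\mu_j-g^{-1}\sum_l\Re C_{jl}\,e^{\xi_l}
\]
lies well within the neighborhood of $f$ allowed in Proposition \ref{p:LV}. The $C_{jl}$ are continuous in the wave vectors and in $\nu$. So the same holds on an open set $\mathcal O$ of configurations.

Apply Proposition \ref{p:lattice} to $\mathcal O$. Since $\nu_0$ is arbitrary, the set $\mathcal E$ of those $\nu$ for which this yields no lattice is locally finite in $(0,\nu_*)$. Fix $\nu\notin\mathcal E$, and let $\mathbb L$, $r_j$ and $B_0$ be the corresponding data.

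\emph{Step 2: the center manifold.} For $B$ near $B_0$, consider perturbations of $U\hat{\bm x}$ with horizontal spectrum in $B\mathbb L$. A linear change of the horizontal coordinates and velocity components puts them on a fixed torus, with the standard divergence constraint. The equation becomes an evolution equation in the Hilbert space of solenoidal $L^2$ fields. Its right side is an analytic function of $B$ and of the field in $H^2\cap H^1_0$, and it commutes with horizontal translations.

At $B_0$ the linear part is sectorial with compact resolvent. Its center space is spanned by the $\bm v_j$ and their conjugates. The center manifold theorem in Hilbert spaces, with parameters and symmetry \cite[Chapter 2]{HI}, gives a locally invariant manifold of class $C^8$. It is parametrized by $z\in\mathbb C^4$, and the reduced equation commutes with translations. By property (4), every equivariant monomial of degree at most six in the $j$th equation is $z_j$ times a monomial in the $|z_l|^2$. Hence
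\[
\frac{dz_j}{dt}=z_j\Big(\lambda_j(B)+\sum_lC_{jl}(B)|z_l|^2+q_j\Big)+O(|z|^7).
\]
Here $q_j$ is a quadratic form in the $|z_l|^2$, the remainder has derivative $O(|z|^6)$, and $C_{jl}(B_0)$ is given by \eqref{C}.

\emph{Step 3: rescaling.} By Proposition \ref{p:branch}, $\Re\lambda_j(B)$ is a positive multiple of $\mathfrak h(Br_j)$. So by property (3), for every small $a>0$ there is $B=B_0+O(a^2)$ \emph{with rational entries} such that $\Re\lambda_j(B)=-ga^2(\mu_j+O(a))$. Put
\[
z_j=a\exp\big(\xi_j/2+i\vartheta_j/a^3\big),\qquad \tilde t=-2ga^2t .
\]
The reduced equation becomes
\[
\frac{d\xi}{d\tilde t}=\tilde f(\xi)+O(a),\qquad \frac{d\vartheta}{d\tilde t}=O(a).
\]
The errors are $O(a)$ in $C^1$, uniformly near $\mathcal G\times\R^4$. For small $a$, Proposition \ref{p:LV} applies.

\emph{Step 4: the invariant set.} Let $\mathcal K^+$ be the set of points of the center manifold whose orbit satisfies $\xi\in\mathcal G$ for all $\tilde t\ge0$. It is compact and invariant for $\tilde t\ge0$, and the flow on it has topological entropy at least $T^{-1}\log2$ in the time $\tilde t$. Let $\mathcal K$ be the intersection of its forward images, with $U\hat{\bm x}$ added back. This set contains the nonwandering set, so it has the same entropy. Entropy is invariant under time reversal, so it is positive in the physical time as well.

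The orbits in $\mathcal K$ are solutions of \eqref{NS} for all $t\in\R$, and they are smooth by parabolic regularity. They lie within $O(a)$ of $U\hat{\bm x}$ in $L^\infty$, hence within $\rho$ if $a$ is small. Finally, $B$ is rational, so $B\mathbb L\subset n^{-1}\mathbb Z^2$ for some integer $n$. All these solutions therefore have period $L=2\pi n$ in both $x$ and $z$.
\end{proof}

\end{document}
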